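\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Pp}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\bcp}{\overline{\operatorname{cap}}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cc}{\mathfrak c}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\title{Fluctuations of the capacity of the range of tree-indexed random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We find the fluctuations of the capacity of a critical branching random walk with $n$ particles in every dimension $d\ge6$. They are Gaussian of order $\sqrt n$ for $d\ge9$, and Gaussian of order $\sqrt{n\log n}$ for $d=8$. For $d=7$ and $d=6$ they have orders $n^{3/4}$ and $n/(\log n)^2$, and the limit is a non-Gaussian renormalised energy of the Brownian snake. We also prove the law of large numbers of Bai and Wan under second moment assumptions alone.
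\end{abstract}

\section{Introduction}
Let $(S_j)$ be a random walk on $\Z^d$ with step law $\eta$, and let $\tau_A^+=\inf\{j\ge1:S_j\in A\}$. The \emph{capacity} of a finite set $A\subset\Z^d$ is
\[
\cp A=\sum_{z\in A}\mathsf P_z(\tau_A^+=\infty).
\]
Take a Galton--Watson tree $T$ with offspring law $\mu$, and put independent displacements of law $\theta$ on its edges. The position $X_u$ of a vertex $u$ is the sum of the displacements between the root and $u$. We write $R_n$ for the range $\{X_u:u\in T\}$ of this \emph{branching random walk} conditioned on $\#T=n$. Only those $n$ for which the conditioning makes sense are considered. Our standing assumptions are
\begin{equation}\label{H}
\left.\begin{array}{l}
\mu\text{ has mean }1\text{ and variance }\sigma^2\in(0,\infty),\\
\theta,\eta\text{ are centred, with finite invertible covariance matrices }\Gamma_\theta,\Gamma_\eta,\\
\eta\text{ is irreducible.}
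\end{array}\right\}
\end{equation}

\begin{theorem}\label{lln}
Assume \eqref{H}. The following limits hold in $L^p$ for every $p<\infty$.
\begin{enumerate}
\item If $d\ge7$, then $\cp R_n/n\to\cc$ for a constant $\cc=\cc(d,\mu,\theta,\eta)>0$.
\item If $d=6$, then $\frac{\log n}{n}\cp R_n\to2C_G^{-1}$, where
\[
C_G=\sigma^2\kappa,\qquad\kappa=\frac1{(2\pi)^3}\int_0^\infty\frac{ds}{\sqrt{\det(\Gamma_\theta+s\Gamma_\eta)}}.
\]
\end{enumerate}
\end{theorem}

To describe the next order, let $\mathbf e$ be a normalised Brownian excursion. Given $\mathbf e$, let $(W_s)_{s\in[0,1]}$ be the centred Gaussian process with covariance $\frac2\sigma(\min_{[s,t]}\mathbf e)\Gamma_\theta$, that is, the head of the Brownian snake. With $q_r$ the density of $\mathcal N(0,r\Gamma_\eta)$, set
\[
\mathcal I_\varepsilon=\int_0^1\!\int_0^1\!\int_\varepsilon^\infty q_r(W_t-W_s)\,dr\,ds\,dt.
\]

\begin{theorem}\label{clt}
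Assume \eqref{H} and that $\mu$ has a finite fifth moment. For $d=6,7$, the limit $\gamma_d=\lim_{\varepsilon\to0}(\mathcal I_\varepsilon-\E\mathcal I_\varepsilon)$ exists in $L^2$, and it is neither constant nor Gaussian. Put $\mathcal C_n=\cp R_n-\E\cp R_n$. There are constants $\sigma_d>0$ such that the following limits hold in law, together with convergence of the variances.
\begin{enumerate}
\item If $d\ge9$, then $\mathcal C_n/\sqrt n\to\mathcal N(0,\sigma_d^2)$.
\item If $d=8$, then $\mathcal C_n/\sqrt{n\log n}\to\mathcal N(0,\sigma_8^2)$.
\item If $d=7$, then $n^{-3/4}\mathcal C_n\to-\cc^2\gamma_7$.
\item If $d=6$, then $\frac{(\log n)^2}{n}\mathcal C_n\to-4C_G^{-2}\gamma_6$.
\end{enumerate}
\end{theorem}

The same method applies to the number of visited sites.

\begin{theorem}\label{range}
Under the assumptions of Theorem \ref{clt}, if $d\ge7$, then $(\#R_n-\E\#R_n)/\sqrt n$ converges in law to a non-degenerate centred Gaussian variable.
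\end{theorem}

\begin{remark}
\begin{enumerate}
\item Bai and Wan \cite[Theorem 1.1]{BW} proved the limits of Theorem \ref{lln} in probability. They required $\theta$ to be symmetric with a stretched exponential moment, $\eta$ to have $d+1$ moments and, for $d=6$, $\mu$ to have five moments. The moments kept in \eqref{H} are just those that enter $C_G$.
\item Our $C_G$ is their constant, with the Gaussian integrals carried out. For geometric $\mu$ and simple random walks it equals $27\pi^{-3}$. The value $9\pi^{-3}$ in the arXiv text of \cite{BW} comes from taking $\frac12$ for $\E\int_1^e|B_t|^{-2}dt$, which is $\frac32$ when $B$ has covariance $\frac16\mathrm I_6$.
\item A central limit theorem for $\cp R_n$ in sufficiently high dimensions is conjectured in \cite[Section 5.2]{BW}. Theorem \ref{clt} proves it under weaker hypotheses than those of the critical case of \cite{BW}, and shows that the scale $\sqrt n$ is correct exactly when $d\ge9$.
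\end{enumerate}
\end{remark}

For the range of a simple random walk, the law of large numbers for the capacity is due to Jain and Orey \cite{JO}. The fluctuations were found by Asselah, Schapira and Sousi for $d\ge6$ \cite{ASS1} and $d=4$ \cite{ASS2}, and by Schapira for $d=5$ \cite{Sc}. The approach of \cite{ASS1,ASS2} is to halve the path repeatedly and study the interaction between the halves, as Le Gall \cite{LG} did for the size of the range.

For branching random walks, the first order of $\#R_n$ was obtained by Le Gall and Lin \cite{LL1,LL2} and by Zhu \cite{Zhu}. After \cite{BW}, Bai and Hu \cite{BH1,BH2} proved that $n^{-(d-2)/4}\cp R_n$ converges in law for $d=3,4,5$. The closest result on fluctuations is also theirs \cite{BH3}. It concerns the number of new sites visited by a simple random walk indexed by an infinite geometric tree. They obtain a linear variance for $d>8$ and a central limit theorem for $d>16$, and conjecture a linear variance for $d\ge7$. Theorem \ref{range} reaches this threshold for conditioned trees. We know of no earlier result on the fluctuations of the capacity for $d\ge6$.

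As in \cite{BW}, and following Lawler \cite{La}, the constant in dimension six comes from the concentration of a sum of Green's functions. We need only the mean of this sum and its lower tail, which is why second moments suffice. For the fluctuations, we replace the halving of a path by a discrete form of Aldous' splitting of the continuum random tree at a random branch point \cite{Al94}. This gives recursions like those for Quicksort \cite{Ro}, and from them a moment inequality for arbitrary functionals of spatial trees (Proposition \ref{moment}). That inequality plays the role of Janson's variance bound for additive functionals \cite{Ja16}.

Section \ref{s2} sets up the splitting and the moment inequality. Theorem \ref{lln} is proved in Section \ref{s3}, and Theorems \ref{clt} and \ref{range} in Section \ref{s4}. Section \ref{s5} lists what remains open.

The positive constants $c,C$, and those implied by $\lesssim$, may change from line to line. Unless stated otherwise, they depend only on $d,\mu,\theta,\eta$.

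\section{Preliminaries}\label{s2}
\subsection{Trees and spatial trees}
Spatial trees are considered up to translation, and $T_u$ is the subtree formed by $u$ and its descendants. Let $\xi,\xi_1,\xi_2,\dots$ be i.i.d.\ with law $\mu$, and put
\[
V_m=\sum_{i\le m}(\xi_i-1),\qquad\pi_m=\Pp(\#T=m)=\tfrac1m\Pp(V_m=-1),\qquad\pi_m^\bullet=\Pp(V_{m-1}=0).
\]
Sizes always range over the \emph{admissible} $m$, those with $\pi_m>0$. If $h$ is the greatest common divisor of the support of $\mu$, a large $m$ is admissible exactly when $m\equiv1\pmod h$. With $\omega=h/\sqrt{2\pi\sigma^2}$, the local limit theorem and \cite[Lemma 2.1]{Ja06} give
\begin{gather}
m\pi_m\sim\pi_m^\bullet\sim\max_D\Pp(V_m=D)\sim\omega m^{-1/2},\label{llt}\\
\Pp(V_m=-D)\lesssim m^{-1/2}e^{-cD^2/m}\qquad(m\ge1,\ D\ge0).\label{gauss}
\end{gather}
A \emph{pattern} is a connected set of $j$ vertices with prescribed offspring numbers $k_1,\dots,k_j$. Let $D$ be the number of their children outside the pattern. By the cycle lemma, given $\#T=n$, the mean number of occurrences of the pattern is
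\begin{equation}\label{pattern}
\mu(k_1)\cdots\mu(k_j)\,\Pp(V_{n-j}=-D)/\pi_n.
\end{equation}
The probability that it occurs at the root is this quantity times $D/(n-j)$, a factor read as $1$ if $j=n$.

A \emph{state} is a pair $x=(n,\circ)$ or $x=(n,\bullet)$, of size $|x|=n$ and of \emph{unpointed} or \emph{pointed} type. The law $\Pp_{(n,\circ)}$ is that of the conditioned branching random walk. Under $\Pp_{(n,\bullet)}$, the tree is moreover biased by its number of leaves, and a uniform leaf is called the \emph{mark}. The mean number of leaves is $\mu(0)\pi_n^\bullet/\pi_n\asymp n$. Hence
\begin{equation}\label{density}
\Pp_{(n,\bullet)}\text{ has a bounded density with respect to }\Pp_{(n,\circ)}\text{ with a uniform vertex marked.}
\end{equation}

\begin{lemma}\label{count}
Let $|x|=n$.
\begin{enumerate}
\item If $x$ is unpointed, the mean number of ordered pairs of vertices at distance $k$ is at most $(1+o(1))n(2+\sigma^2(k-1))$, uniformly in $1\le k\le\sqrt n$.
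\item The mean number of vertices at depth $k$ is $\lesssim(1+k)e^{-ck^2/n}$. So the depth of a uniform vertex, or of the mark, has mean $\lesssim\sqrt n$, and the height has mean $o(n)$.
\item Suppose $\E\xi^3<\infty$, and let $o$ be the root or the mark. The mean number of pairs $(u,u')$ such that $o,u,u'$ are at distances $a_0,a_1,a_2$ from their median is $\lesssim(1+\ell)e^{-c\ell^2/n}$, where $\ell=a_0+a_1+a_2$.
\item The depth of the mark, divided by $\sqrt n$, converges in law.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a rooted tree with $\ell$ edges, whose vertex $i$ has $c_i$ children. Write $(k)_c$ for the falling factorial. Summing \eqref{pattern}, the mean number of embeddings of this tree under $\Pp_{(n,\circ)}$ is
\[
\prod_i\E[(\xi)_{c_i}]\cdot\Pp(V_{n-\ell-1}=-D)/\pi_n.
\]
Here $D=\sum_i(\hat\xi_i-c_i)$, where the $\hat\xi_i$ have laws proportional to $(k)_{c_i}\mu(k)$ and are independent of each other and of $V$. A path of length $k$ has two rootings of weight $1$ and $k-1$ rootings of weight $\sigma^2$. So (1) follows from \eqref{llt}.

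In (2) and (3), all but five of the $c_i$ equal $1$, whence $\Pp(D<c\ell)\lesssim e^{-c\ell}$. By \eqref{gauss}, the mean number of embeddings is $\lesssim ne^{-c\ell^2/n}$; when $\ell>n/2$ the exponential absorbs any power of $n$. There are at most $\ell+1$ rootings, so \eqref{density} gives (3) for the mark. When $o$ is the root there is one rooting, the factor $D/(n-\ell-1)$ appears, and $\E D\lesssim1+\ell$ because $c_i\le2$. This gives (3) for the root, and also (2), where $c_i\le1$ and two moments suffice.

Finally, the mark has depth $k$ with probability $\E[\frac D{n-k-1}\one_{\{V_{n-k-1}=-D\}}]/\pi_n^\bullet$, where $D$ is a sum of $k$ i.i.d.\ variables of mean $\sigma^2$. For $k\asymp\sqrt n$, the local limit theorem bounds this below by $(1+o(1))\frac{\sigma^2k}ne^{-\sigma^2k^2/2n}$. These weights have total mass tending to $1$, which proves (4).
\end{proof}

\subsection{The splitting model}\label{splitting}
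In this subsection and in Section \ref{ineq}, we assume $\E\xi^5<\infty$.

Let $|x|=n\ge2$. If $x$ is unpointed, choose a uniform ordered pair $(u,v)$ of distinct vertices. If $x$ is pointed, let $v$ be the mark and let $u$ be uniform among the other vertices. Let $w$ be the last common ancestor of $u$ and $v$, and let $k\ge1$ be its number of children. We split $T$ into the following \emph{pieces}:
\begin{itemize}
\item the top piece $P_0$, which is $T$ without the strict descendants of $w$, pointed at $w$;
\item the subtrees $P_1,\dots,P_k$ of the children of $w$, of which only the one containing the mark of $T$, if any, is pointed.
\end{itemize}
The piece $P_i$ has size $m_i<n$ and state $x_i$. We call $P_0$ and the pieces containing $u$ or $v$ \emph{major}, and the others \emph{minor}. The \emph{split data} are $k$, the sizes, and the indices of the pieces containing $u$ and $v$. Define two Markov kernels on states by
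\[
\cP(x,y)=\E_x\sum_i\frac{m_i}n\one_{\{x_i=y\}},\qquad
\cQ(x,y)=\frac{1+\one_{\{x,y\text{ have the same type}\}}}3\cdot\frac{|y|^{1/2}\one_{\{|y|<n\}}}{\Sigma_n},
\]
where $\Sigma_n=\sum_{m<n}m^{1/2}$.

\begin{lemma}\label{split}
Given the split data, the pieces and the displacements from $w$ to its children are independent, and $P_i$ has law $\Pp_{x_i}$. Moreover, the following hold as $n\to\infty$.
\begin{enumerate}
\item With probability tending to $1$ there are three major pieces. Their sizes divided by $n$ converge in law to $\mathrm{Dirichlet}(\frac12,\frac12,\frac12)$, and the total size of the minor pieces is tight.
\item $\E_xk$ and $\E_x\Lambda^4$ are bounded, where $\Lambda=\sum_i(m_i/n)^{1/6}$.
\item $\sum_y|\cP(x,y)-\cQ(x,y)|\,(n/|y|)^{3/4}\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The weight of a tree factorises over the pieces, and the number of choices of $u,v$ depends only on the split data. This gives the independence. Split data with $u\in P_i$, $v\in P_j$ and $i,j\ge1$ have probability
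\begin{equation}\label{splitlaw}
\Omega^{-1}\mu(k)\,\pi^\bullet_{m_0}\cdot m_i\pi_{m_i}\cdot\tilde\pi_{m_j}\prod_{l\text{ minor}}\pi_{m_l}.
\end{equation}
Here $\tilde\pi_m=m\pi_m$ and $\Omega=n(n-1)\pi_n$ in the unpointed case, while $\tilde\pi_m=\pi_m^\bullet$ and $\Omega=(n-1)\pi_n^\bullet$ in the pointed case. In both cases $\Omega\sim\omega\sqrt n$. If $w\in\{u,v\}$, the factor of the corresponding major piece is absent.

Fix $k$ and the minor sizes, and let the three major sizes be of order $n$. Then \eqref{splitlaw} is equivalent to $\omega^2\mu(k)(nm_0m_im_j)^{-1/2}\prod_l\pi_{m_l}$. Summing over $k,i,j$ and the minor sizes gives $\frac{h^2}{2\pi}(nm_0m_im_j)^{-1/2}$, a lattice version of the Dirichlet density. Its total mass tends to $1$, which proves (1). It also shows that $\cP(x,y)\ge(1-o(1))\cQ(x,y)$ when $|y|/n$ stays in a compact subset of $(0,1)$. Hence $\cP(x,\cdot)-\cQ(x,\cdot)\to0$ in total variation.

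Summing \eqref{splitlaw} over the major pieces instead, the joint law of $k$ and the minor sizes is $\lesssim k^2\mu(k)\prod_l\pi_{m_l}\one_{\{m_l\le n\}}$. So $\E_xk\lesssim1$. We have $\sum_{m\le n}\pi_m\le1-cn^{-1/2}$ and $\sum_{m\le n}(m/n)^{2/3}\pi_m\lesssim n^{-1/2}$. H\"older's inequality then gives
\[
\E_x\Lambda^4\lesssim1+\E_x\Big[k^3\sum_{l\text{ minor}}(m_l/n)^{2/3}\Big]\lesssim1+\sum_kk^6\mu(k)n^{-1/2}e^{-ck/\sqrt n}\lesssim1.
\]
Finally, $\sum_{|y|\le\delta n}\cP(x,y)(n/|y|)^{3/4}\le\delta^{1/12}\E_x\Lambda$, and the same sum for $\cQ$ is $\lesssim\delta^{3/4}$. This proves (3).
\end{proof}

We iterate the splitting until only singletons remain. The tree $T$ and all the pieces that arise are called \emph{nodes}. The states of the nodes containing a uniform vertex form a Markov chain with kernel $\cP$, which we call the \emph{tagged chain}. By induction, an edge leaving a node either joins its root to the parent of that root, or joins its mark to a child of the mark. In particular, an unpointed node is of the form $T_u$.

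For $1\le M<n$, the \emph{$M$-blocks} are the maximal nodes of size at most $M$. They partition $T$. Let $\cF_M$ be generated by the split data of the nodes of size greater than $M$. Given $\cF_M$, the $M$-blocks are independent, with the laws prescribed by their states.

\begin{lemma}\label{nodes}
Let $\mathcal A$ be a family of nodes with sizes in $(m/2,m]$, such that the membership of a node is determined by the split data of the nodes strictly containing it. Let $q$ be the probability that a uniform vertex lies in a node of $\mathcal A$.
\begin{enumerate}
\item $\E\#\mathcal A\lesssim qn/m$.
\item Let $2\le p\le4$. Let $t_I$ be a function of the node $I$ and its split which, given the state of $I$, is centred and has $L^p$ norm at most $\tau$. Then $\|\sum_{I\in\mathcal A}t_I\|_p\lesssim\tau q^{1/p}\sqrt{n/m}$.
\item The $M$-blocks of size at most $M'$ have mean total size $\lesssim nM'/M$.
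\item If $M$ is large and $n>2M$, the mean number of unpointed $M$-blocks of size at least $M/2$ is at least $cn/M$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $N_r$ count the nodes of $\mathcal A$ that are strictly contained in exactly $r$ others. These nodes are disjoint, so $N_r\le2n/m$. The tagged chain leaves $(m/2,m]$ within $m$ steps. For large $m$ it does so with probability at least $c$ at each step, by Lemma \ref{split}(3). Hence $\E N_r\lesssim q\rho^rn/m$ for some $\rho<1$, and (1) follows.

Given the split data of all nodes not contained in one of these $N_r$ nodes, their variables $t_I$ are independent and centred. By the Marcinkiewicz--Zygmund inequality, their sum has $p$-th moment $\lesssim\tau^p\E N_r^{p/2}\lesssim\tau^pq\rho^r(n/m)^{p/2}$. Summing the norms over $r$ gives (2).

By (1), there are on average $O(n/M)$ nodes larger than $M$, and each has on average $O(1)$ pieces. This gives (3). By (3), for a large constant $C$, the tagged chain visits a size in $(2M,CM]$ with probability at least $\frac12$. By Lemma \ref{split}(3), the state following its first such visit is unpointed, with size in $[M/2,M]$, with probability at least $c$. This gives (4).
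\end{proof}

\subsection{Estimates on random walks and Green's functions}
Replacing $\eta$ by $\frac12(\eta+\delta_0)$ halves all capacities, and doubles $\kappa$ and $\gamma_d$. Our statements are consistent with this change, so we assume that $\eta$ is aperiodic. Put
\[
p_j(z)=\mathsf P_0(S_j=z),\qquad G=\sum_{j\ge0}p_j,\qquad G_K=\sum_{j+1\ge K}p_j\quad(K>0).
\]
The characteristic function of $\eta$ has modulus at most $e^{-c|t|^2}$ on $[-\pi,\pi]^d$. Fourier inversion therefore gives
\begin{equation}\label{GK}
\|G_K\|_\infty\lesssim K^{1-d/2},\qquad|G_K(z)-G_K(z')|\lesssim K^{(1-d)/2}|z-z'|.
\end{equation}
The local limit theorem $\sup_zj^{d/2}|p_j(z)-q_j(z)|\to0$ needs only a finite variance \cite[P7.9]{Sp}. It implies that, as $K\to\infty$,
\begin{equation}\label{GKlim}
\sup_{z\in\Z^d}\Big|K^{d/2-1}G_K(z)-\int_1^\infty q_r(z/\sqrt K)\,dr\Big|\to0.
\end{equation}
Let $Y_k$ be a sum of $k$ independent steps, each with law $\theta$ or its reflection, independent of $S$. The concentration bound \cite[P7.6]{Sp} gives
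\begin{equation}\label{conc}
\sup_z\Pp(Y_k-S_j=z)\lesssim(1+k+j)^{-d/2},\qquad\E G(Y_k)\lesssim(1+k)^{1-d/2}.
\end{equation}
For $d=6$, we combine the local limit theorem for $S$ with the central limit theorem for $Y_k$. As $k\to\infty$, uniformly in the signs of the steps, in $j\asymp k$ and in $z=o(\sqrt k)$,
\begin{equation}\label{mixed}
\E p_j(z+Y_k)\sim(2\pi)^{-3}\det(k\Gamma_\theta+j\Gamma_\eta)^{-1/2}.
\end{equation}
Together with \eqref{conc}, this yields $\E G(Y_k)\sim\kappa k^{-2}$.

\subsection{Capacity}
For a set $A$ of vertices, $\cp A$ denotes the capacity of $\{X_u:u\in A\}$. We write $G(u,v)=G(X_v-X_u)$. For $v\in A$, let $e_A(v)$ be the probability that the walk started at $X_v$ never returns to $\{X_u:u\in A\}$, divided by $\#\{u\in A:X_u=X_v\}$. Define $e_A^*$ in the same way from the reversed walk. The last exit decomposition reads
\begin{equation}\label{lastexit}
\sum_{v\in A}G(u,v)e_A(v)=1=\sum_{v\in A}e_A^*(v)G(v,u),\qquad u\in A.
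\end{equation}
Both $e_A$ and $e_A^*$ take values in $[0,1]$ and have total mass $\cp A$. Both give mass at most $\cp B$ to any $B\subset A$. The next identity is a variant of the decomposition used in \cite{ASS2}.

\begin{lemma}\label{decomp}
If $(A_i)$ is a partition of $A$, then
\[
\sum_i\cp A_i-\cp A=\sum_{i\ne j}\sum_{u\in A_i,\,v\in A_j}e^*_{A_i}(u)G(u,v)e_A(v).
\]
\end{lemma}
\begin{proof}
By \eqref{lastexit}, $\cp A_i=\sum_{u\in A_i,v\in A}e^*_{A_i}(u)G(u,v)e_A(v)$, and the terms with $v\in A_i$ add up to $e_A(A_i)$. Now sum over $i$.
\end{proof}

\subsection{A moment inequality for functionals of spatial trees}\label{ineq}
We first solve the recursion associated with $\cP$.

\begin{lemma}\label{rec}
Let $f$ be a function on states. Suppose that $|f(1,\circ)-f(1,\bullet)|\le B$, and that $|f-\cP f|(x)\le B|x|^{-3/4}$ for $2\le|x|\le N$. Then
\[
|f(y)-f(x)|\lesssim B|y|^{-3/4}\qquad\text{for }|y|\le|x|\le N.
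\]
Consequently, suppose that $f-\cP f=O(|x|^{-a})$. If $0<a<\frac34$, then $f$ is a constant plus $O(|x|^{-a})$. If $a=0$, then $f=O(\log|x|)$. Both statements also hold with $o$ in place of $O$.
\end{lemma}
\begin{proof}
Put $f_\pm(m)=\frac12(f(m,\circ)\pm f(m,\bullet))$ and $\bar f_\pm(n)=\Sigma_n^{-1}\sum_{m<n}m^{1/2}f_\pm(m)$, with $\bar f_+(1)=f_+(1)$. Let
\[
\Delta=f_+-\bar f_+,\qquad D=\max_{m\le N}m^{3/4}\big(|\Delta(m)|+|f_-(m)|\big).
\]
If $m'$ is the admissible size following $m$, then $\bar f_+(m')-\bar f_+(m)=m^{1/2}\Delta(m)/\Sigma_{m'}=O(Dm^{-7/4})$. Hence
\begin{equation}\label{osc}
|f(y)-\bar f_+(n)|\lesssim D|y|^{-3/4},\qquad|y|\le n\le N.
\end{equation}
For $|x|=n$ we have $\cQ f(x)=\bar f_+(n)\pm\frac13\bar f_-(n)$, with the sign given by the type. Write $f-\cQ f=(f-\cP f)+(\cP-\cQ)(f-\bar f_+(n))$. Then \eqref{osc} and Lemma \ref{split}(3) give
\[
|\Delta(n)|+|f_-(n)-\tfrac13\bar f_-(n)|\le(B+o(1)D)n^{-3/4}.
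\]
Also $|\bar f_-(n)|\le(2+o(1))Dn^{-3/4}$. So there is an $n_0$, independent of $f$, such that $n^{3/4}(|\Delta(n)|+|f_-(n)|)\le B+\frac34D$ for $n_0\le n\le N$. For $n<n_0$ the left side is $\lesssim B$, by induction on $n$. Thus $D\lesssim B$, and \eqref{osc} gives the first claim.

For the other claims, apply the first with $N=|x|$ and $B=O(N^{3/4-a})$, or $B=o(N^{3/4-a})$. This compares states whose sizes have a bounded ratio. Then sum over dyadic scales.
\end{proof}

Let $\Phi$ be a real function of spatial trees that ignores the mark and is bounded on trees of each size. Put $g(x)=\E_x\Phi/|x|$, and $\bar\Phi(I)=\Phi(I)-\E_y\Phi$ for a node $I$ of state $y$. The \emph{interaction} $\chi$ and the \emph{increment} $t$ of the first split are
\begin{equation}\label{toll}
\chi=\sum_i\Phi(P_i)-\Phi(T),\qquad
t=\bar\Phi(T)-\sum_i\bar\Phi(P_i)=\sum_im_i\big(g(x_i)-g(x)\big)-\chi.
\end{equation}
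We write $\chi_I,t_I$ for the same quantities in a node $I$. The increment is centred, so
\begin{equation}\label{grec}
g(x)-\cP g(x)=-\E_x\chi/|x|.
\end{equation}

\begin{proposition}\label{moment}
Let $2\le p\le4$ and $\tau(m)=\max_{2\le|y|\le m}(m/|y|)^{1/4}\|\chi\|_{L^p(\Pp_y)}$, with $\tau(m)=0$ for $m<2$. For $|y|\le|x|=n$ and $1\le M<n$, under $\Pp_x$,
\begin{gather}
|g(y)-g(x)|\lesssim\tau(n)n^{-1/4}|y|^{-3/4},\qquad\|t\|_p\lesssim\tau(n),\label{m1}\\
\Big\|\bar\Phi(T)-\sum_{M\text{-blocks }Q}\bar\Phi(Q)\Big\|_p\lesssim\sum_{j\ge0:\ 2^{-j}n>M}2^{j/2}\tau(2^{-j}n).\label{m2}
\end{gather}
The constants do not depend on $\Phi$. For $M=1$, the left side of \eqref{m2} is $\|\bar\Phi(T)\|_p$.
\end{proposition}
\begin{proof}
The first bound is Lemma \ref{rec}, applied to \eqref{grec} with $B=\tau(n)n^{-1/4}$. It gives $|t|\le C\tau(n)\Lambda+|\chi|$, hence the second bound. The variable in \eqref{m2} is the sum of $t_I$ over the nodes larger than $M$. Group these by size into the intervals $(2^{-j-1}n,2^{-j}n]$ and apply Lemma \ref{nodes}(2).
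\end{proof}

\section{The law of large numbers}\label{s3}
In this section we assume only \eqref{H} and work under $\Pp_{(n,\circ)}$. The conclusions pass to pointed trees by \eqref{density}. Let $U(v)=\sum_{u\in T}G(u,v)$. Summing the first identity in \eqref{lastexit} over $u\in A$ gives
\begin{equation}\label{mass}
\#A=\sum_{v\in A}e_A(v)\sum_{u\in A}G(u,v).
\end{equation}
We take first $A=\{U\le s\}$ and then $A=T$. For every $s>0$, this yields
\begin{equation}\label{sandwich}
\frac{\#\{v:U(v)\le s\}}s\le\cp T\le\frac ns+\#\{v:U(v)<s\}.
\end{equation}
Let $v_r$ be the $r$-th ancestor of $v$. Let $\nu_r$ be the probability measure that gives mass $\Pp(T=\mathbf t)$ to each pair $(\mathbf t,v)$, where $\mathbf t$ is a finite tree and $v\in\mathbf t$ has depth $r$.

\subsection{The super-critical dimensions}
\begin{proof}[Proof of Theorem \ref{lln} (1)]
Use Lemma \ref{count}(1) and \eqref{conc} for distances up to $\sqrt n$, and the trivial bound $n^2$ on the number of remaining pairs. This gives
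\begin{equation}\label{far}
\limsup_n\frac1n\E\sum_{\operatorname{dist}(u,v)>r}G(u,v)\lesssim\sum_{k>r}k^{2-d/2}.
\end{equation}
Let $e_r(v)=e_A(v)$, where $A$ is the ball of radius $r$ about $v$ in the tree. A union bound and $G(0)\ge1$ show that
\[
0\le e_r(v)-e_T(v)\le\sum_{u:\ \operatorname{dist}(u,v)>r}G(v,u).
\]
By \eqref{far}, the convergence follows once $n^{-1}\sum_ve_r(v)$ converges in probability to a constant for each $r$.

Given the tree, $e_r(v)$ and $e_r(v')$ are independent when $\operatorname{dist}(v,v')>2r$. By Lemma \ref{count}(1), the conditional variance of $\sum_ve_r(v)$ therefore has mean $O(n)$. The conditional mean of $e_r(v)$ is a bounded function of $(T_{v_r},v)$. For each finite tree $\mathbf t$, the proportion of vertices $u$ with $T_u=\mathbf t$ tends to $\Pp(T=\mathbf t)$ in probability \cite{Al91,Ja16}. So the empirical law of $(T_{v_r},v)$ tends to $\nu_r$, as required.

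Since $\cp T\le n$, the convergence holds in every $L^p$. Finally $\E\sum_vU(v)\lesssim n$ by \eqref{far}. Markov's inequality and \eqref{sandwich} then give $\cc>0$.
\end{proof}

\subsection{The critical dimension}
Let $d=6$ and $L_n=\frac12C_G\log n$. Computing as for \eqref{far}, now with $\E G(Y_k)\sim\kappa k^{-2}$, we get
\begin{equation}\label{meanU}
\E\sum_vU(v)\le(1+o(1))nL_n.
\end{equation}

\begin{lemma}\label{tail}
For each $\varepsilon>0$ there is $\delta>0$ such that $\E\#\{v:U(v)<(1-\varepsilon)L_n\}=O(n^{1-\delta})$.
\end{lemma}
\begin{proof}
We first work under $\nu_N$, with displacements of law $\theta$. The ancestors $v_1,\dots,v_N$ independently have $\hat\xi-1$ further children, where $\hat\xi$ is size-biased and $\E[\hat\xi-1]=\sigma^2$. These children start independent Galton--Watson trees, which form the \emph{bush} of $v_i$. The process $Y_i=X_v-X_{v_i}$ is a $\theta$-walk. We use the scales $R^j$, $0\le j\le J$, where $R\ge16$ is an integer and $N=R^J$.

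\emph{Bad scales.} Call $j$ bad if $|Y_{R^j}|>AR^{j/2}$. Let $\Delta_0=Y_1$ and $\Delta_l=Y_{R^l}-Y_{R^{l-1}}$. The number of bad scales is at most $\sum_{l\le J}H_l$, where
\[
H_l=\#\{j\ge l:|\Delta_l|>A2^{l-j-1}R^{j/2}\}.
\]
The $H_l$ are independent, and $\Pp(H_l>s)\lesssim A^{-2}(4/R)^s$ for integers $s\ge0$ by Chebyshev's inequality. So $\E e^{H_l}\le1+CA^{-2}$. We fix $A$, independently of $R$, so that more than $\varepsilon J$ scales are bad with probability $O(e^{-\varepsilon J/2})$.

\emph{Good scales.} Fix a large integer $b$. If the bush of $v_i$ has more than $b$ trees, put $U_i=0$. Otherwise, let $U_i$ be the sum of $G_{i/b}(X_v-X_u)$ over the vertices $u$ of the bush within distance $bi$ of $v_i$. The number of terms has mean $O_b(i)$ and second moment $O_b(i^3)$, and each term is $O_b(i^{-2})$. Let $\mathcal G_j$ be generated by the spine and the bushes up to index $R^j$, and put $Z_j=\sum_{R^j<i\le R^{j+1}}U_i$. Then $\E[Z_j^2\mid\mathcal G_j]\le C(b,R)$.

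Suppose that $j$ is not bad and that $i/R^j$ exceeds a constant depending on $A,b,\varepsilon$. By \eqref{mixed},
\[
\E[U_i\mid\mathcal G_j]\ge(1-\varepsilon)\frac{\E[\hat\xi-1;\,\hat\xi-1\le b]}{(2\pi)^3\,i}\int_0^b\!\int_{1/b}^\infty\frac{ds\,dl}{\sqrt{\det((1+l)\Gamma_\theta+s\Gamma_\eta)}}.
\]
For $b$ large this is at least $(1-2\varepsilon)\sigma^2\kappa/i$, because $\int_0^\infty(1+l)^{-2}dl=1$. We then fix $R$ so large that $\E[Z_j\mid\mathcal G_j]\ge(1-3\varepsilon)C_G\log R$ whenever $j$ is not bad. Since $e^{-s}\le1-s+s^2$ for $s\ge0$, a small fixed $\alpha>0$ satisfies
\[
\E[e^{-\alpha Z_j}\mid\mathcal G_j]\le\exp\big(-\alpha(1-4\varepsilon)C_G\log R\cdot\one_{\{j\text{ not bad}\}}\big).
\]
Now $U(v)\ge\sum_{j<J}Z_j$. Markov's inequality for the resulting supermartingale, and the bound on bad scales, give some $\delta>0$ such that
\[
\nu_N\big(U(v)<(1-6\varepsilon)C_G\log N\big)=O(N^{-\delta}).
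\]

\emph{Conditioned trees.} Take $J$ maximal with $N\le n^{1/2-\varepsilon}$. By \eqref{pattern}, the mean number of $v$ for which $(T_{v_N},v)$ equals a given pair of size $m$ is $\pi^\bullet_{n-m+1}/\pi_n$ times the $\nu_N$-mass of that pair. This factor is $O(n)$ for $m\le n/2$. By Lemma \ref{count}(2), the pairs of size $m$ have $\nu_N$-mass $O(N\pi_m)$, so the sizes $m>n/2$ contribute $O(N\sqrt n)$ vertices. On average $O(N^2)$ vertices have no $N$-th ancestor. Restricting the sum $U(v)$ to $T_{v_N}$ only decreases it, and the lemma follows after renaming $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lln} (2)]
By \eqref{meanU} and Lemma \ref{tail}, $U(v)/L_n\to1$ in probability for a uniform vertex $v$. The lower bound in \eqref{sandwich} shows that $\cp T\ge(1-\varepsilon)n/L_n$ with probability tending to $1$. The upper bound and Lemma \ref{tail} give
\begin{equation}\label{excess}
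\E\big(\cp T-(1+\varepsilon)n/L_n\big)_+=O(n^{1-\delta}),\qquad\delta=\delta(\varepsilon)>0.
\end{equation}
The variable in \eqref{excess} is at most $n$, so each of its $L^p$ norms is $o(n/L_n)$.
\end{proof}

\section{Fluctuations}\label{s4}
From now on $\E\xi^5<\infty$, and $x$ is a state of size $n$. Unless stated otherwise, $g,\chi,t,\tau$ refer to $\Phi=\cp$. Set
\[
d_*=\min(d,\tfrac{42}5),\qquad\beta=\frac{10-d_*}4,\qquad
c_n=\begin{cases}\cc,&d\ge7,\\1/L_n,&d=6,\end{cases}\qquad b_n=c_n^2n^\beta.
\]
Thus $\beta=1,\frac34,\frac12$ for $d=6,7,8$, and $\beta=\frac25$ for $d\ge9$. Write $u\nsim v$ if $u$ and $v$ lie in different pieces of the first split. For a kernel $\varphi$ and weights $f,f':T\to[0,1]$, put
\[
J[\varphi;f,f']=\sum_{u\nsim v}f(u)\varphi(X_v-X_u)f'(v),\qquad J[\varphi]=J[\varphi;1,1],\qquad J=J[G].
\]
Let $e=e_T$, and let $e^*=e^*_{P_i}$ on $P_i$. Lemma \ref{decomp} says that
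\[
0\le\chi=J[G;e^*,e]\le J.
\]

\subsection{Estimates on Green's functions}
\begin{proposition}\label{energy}
Let $d\ge6$ and $p=\frac{41}{20}$. For all $\varepsilon>0$,
\[
\|J[G-G_{\varepsilon\sqrt n}]\|_2\lesssim\varepsilon^{\beta/3}n^\beta,\qquad\|J\|_p\lesssim n^\beta.
\]
\end{proposition}
\begin{proof}
Put $K=\varepsilon\sqrt n$ and $\lambda=2\beta/3$. Condition on the split data, and fix two pieces $P,P'$ of sizes $m,m'$. Let $o,o'$ be their vertices closest to $w$; each is a root or a mark. We bound the second moment of $\sum_{u\in P,v\in P'}(G-G_K)(X_v-X_u)$.

Take $u,u'\in P$ and $v,v'\in P'$. Let $a_0,a_1,a_2$ be the distances of $o,u,u'$ from their median, and define $a'_0,a'_1,a'_2$ likewise from $o',v,v'$. Put $s_i=1+a_i+a_i'$. Given the trees,
\[
\E\big[p_j(X_v-X_u)\,p_{j'}(X_{v'}-X_{u'})\big]=\Pp(\zeta_0+\zeta_1=0,\ \zeta_0+\zeta_2=0).
\]
Here the $\zeta_i$ are independent, and $\zeta_0$ is the displacement between the two medians. By \eqref{conc}, the atoms of $\zeta_i$ are $\lesssim r_i^{-d_*/2}$, where $(r_0,r_1,r_2)=(s_0,s_1+j,s_2+j')$. So the probability is $\lesssim(r_{\max}r_{\rm mid})^{-d_*/2}$, where $r_{\max}\ge r_{\rm mid}$ are the two largest $r_i$.

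Let $\ell=\sum a_i$ and $\ell'=\sum a_i'$. By Lemma \ref{count}(3), the mean number of quadruples with these distances is
\begin{equation}\label{quad}
\lesssim(1+\ell)(1+\ell')e^{-c\ell^2/m-c\ell'^2/m'}\lesssim r_{\max}^{2-2\beta}(mm')^{\beta/2}e^{-c'\ell^2/m-c'\ell'^2/m'}.
\end{equation}
Since $d_*/2=5-2\beta\ge3$, we have
\[
r_{\max}^{2-2\beta}(r_{\max}r_{\rm mid})^{-d_*/2}=r_{\max}^{-3}r_{\rm mid}^{-d_*/2}\le r_0^{\lambda-2}r_1^{\lambda-3}r_2^{\lambda-3}.
\]
Indeed, both sides have degree $2\beta-8$, and no exponent on the right is below $-3$. Next,
\[
\sum_{j+1<K}(s+j)^{\lambda-3}\lesssim s^{\lambda-2}\min(K/s,1)\le K^{\lambda/2}s^{\lambda/2-2}.
\]
Use $s_i^2\ge(1+a_i)(1+a_i')$, and sum over the six distances against the Gaussian factor in \eqref{quad}. The second moment is then
\[
\lesssim K^\lambda(mm')^{\beta/2+\lambda/4+\lambda/8+\lambda/8}=K^{2\beta/3}(mm')^{5\beta/6}.
\]
Since $5\beta/12\ge\frac16$, Minkowski's inequality bounds the conditional $L^2$ norm of $J[G-G_K]$ by $CK^{\beta/3}n^{5\beta/6}\Lambda^2$. The first claim follows from Lemma \ref{split}(2).

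For $\varepsilon\le1$, \eqref{GK} gives the deterministic bound $J[G_K]\le C\varepsilon^{-4}n^\beta$. By Chebyshev's inequality, $\Pp(J>2C\varepsilon^{-4}n^\beta)\lesssim\varepsilon^{8+2\beta/3}$. So $n^{-\beta}J$ is bounded in $L^p$ for every $p<2+\beta/6$.
\end{proof}

For $d\ge7$, we therefore have $\tau(m)\lesssim m^\beta$ with $p=\frac{41}{20}$. Lemma \ref{rec} and Proposition \ref{moment} yield
\begin{equation}\label{crude}
g(x)=\cc+O(n^{\beta-1}),\qquad
\|\bcp\,T\|_p\lesssim\begin{cases}n^{3/4},&d=7,\\\sqrt n\log n,&d=8,\\\sqrt n,&d\ge9.\end{cases}
\end{equation}

\subsection{From the capacity to Green's functions}
In this subsection $6\le d\le8$. Define $J_M[\varphi;f,f']$ like $J[\varphi;f,f']$, but with each $X_u$ replaced by the position of the root of its $M$-block. For $K=\varepsilon\sqrt n$ with $\varepsilon\le1$, and for any random weights,
\begin{equation}\label{block}
\|J[G_K;f,f']-J_M[G_K;f,f']\|_2\lesssim\varepsilon^{-4}(M/n)^{1/8}n^\beta.
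\end{equation}
Indeed, both terms are $O(\varepsilon^{-3}n^\beta)$ by \eqref{GK}. By Lemma \ref{count}(2), the replacement moves a uniform vertex by $O(M^{1/4})$ on average. The Lipschitz bound in \eqref{GK} then shows that the difference is $O(\varepsilon^{-7/2}(M/n)^{1/4}n^\beta)$ in $L^1$, and \eqref{block} follows by interpolation.

\begin{proposition}\label{average}
We have $\|\chi-c_n^2J\|_2=o(b_n)$. For $d=7,8$, this norm is $O(b_n(\log n)^{-2})$.
\end{proposition}
\begin{proof}
Let $\delta_n=e^{-\sqrt{\log n}}$ and $M=\delta_nn$. Sums over $Q$ run over the $M$-blocks. By Lemma \ref{nodes}(3), the blocks smaller than $\delta_nM$ have mean total size $O(\delta_nn)$. Put
\[
D=\sum_Q\big|e(Q)-c_n\#Q\big|+\sum_Q\big|e^*(Q)-c_n\#Q\big|.
\]
Both $e$ and $e^*$ give mass at most $\cp Q$ to $Q$, and both have total mass at least $\cp T$. Hence
\begin{equation}\label{D}
D\le4\sum_Q(\cp Q-c_n\#Q)_++2(c_nn-\cp T)_+.
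\end{equation}
Moreover, with $K=\varepsilon\sqrt n$,
\begin{equation}\label{weights}
\big|J_M[G_K;e^*,e]-c_n^2J_M[G_K]\big|\lesssim\varepsilon^{-3}n^{\beta-2}D(c_nn+D).
\end{equation}

Let $d=7$ or $8$. By \eqref{crude}, $\E_y|\cp T-\cc|y||\lesssim|y|^{4/5}$, so $\E D\lesssim\delta_nn$. Also $D\lesssim n$. We treat $G_K$ by \eqref{block} and \eqref{weights}, and $G-G_K$ by Proposition \ref{energy}. This gives
\[
\|\chi-\cc^2J\|_2\lesssim(\varepsilon^{-4}\delta_n^{1/8}+\varepsilon^{1/6})n^\beta,
\]
and we take $\varepsilon=(\log n)^{-12}$.

Let $d=6$, and put $F=\sum_Q(\cp Q-2c_n\#Q)_+$. We have $c_{\#Q}\sim c_n$ on blocks larger than $\delta_nM$, so \eqref{excess} gives $\E F\lesssim\delta_nn$. Since $F\le n$, we get $\|F\|_r\lesssim\delta_n^{1/r}n$ for every $r\ge1$. By \eqref{D} and Theorem \ref{lln}, $\E D=o(c_nn)$ and $D\lesssim c_nn+F$. Hence $\|D\|_4=o(c_nn)$. For fixed $\varepsilon$, \eqref{block} and \eqref{weights} now give
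\[
\|J[G_K;e^*,e]-c_n^2J[G_K]\|_2=o(b_n).
\]

It remains to bound $J[G-G_K;e^*,e]$. Let $K_0=\sqrt n(\log n)^{-9}$. By Proposition \ref{energy}, $\|J[G-G_{K_0}]\|_2=o(b_n)$. For the kernel $\varphi=G_{K_0}-G_K\ge0$, the bounds $e(Q),e^*(Q)\le\cp Q\le\#Q$ give
\[
J_M[\varphi;e^*,e]\le4c_n^2J_M[\varphi]+2nF\|\varphi\|_\infty.
\]
The last term is $o(b_n)$ in $L^2$, because $\delta_n$ decays faster than any power of $\log n$. For the same reason, \eqref{block} lets us replace $J_M$ by $J$ on both sides. By Proposition \ref{energy},
\[
\limsup_nb_n^{-1}\|J[G-G_K;e^*,e]\|_2\lesssim\varepsilon^{1/3},
\]
and the same bound holds for $c_n^2J[G-G_K]$. Let $\varepsilon\to0$.
\end{proof}

In particular, for $6\le d\le8$ we have $\|\chi\|_2\lesssim b_n$, and so $\tau(m)\lesssim b_m$ with $p=2$.

\subsection{Lower bounds on the fluctuations}
We first force the tree to look like a star with $k$ arms.

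\begin{lemma}\label{star}
Let $6\le d\le8$, and let $x$ be unpointed. For every large $k$ there is an event $E_k$, determined by the split data of nodes of size at least $n/4$, such that
\[
\liminf_n\Pp_x(E_k)\ge k^{-Ck},\qquad\limsup_nb_n^{-1}\E_x[\bcp\,T\mid E_k]\le-ck.
\]
\end{lemma}
\begin{proof}
Put $I_0=T$. On $E_k$ we require that, for $i=1,\dots,k$, the node $I_{i-1}$ splits into three major pieces and into minor pieces of total size at most $\log n$. The major pieces are to be a top piece of size at most $n/k^3$, a piece $A_i\ni u$ of size in $[\frac n{4k},\frac n{2k}]$, and a piece $I_i\ni v$. Every $I_i$ is then unpointed and has size at least $n/4$. By Lemma \ref{split}(1), each step succeeds with asymptotic probability at least $ck^{-2}$.

On $E_k$, $\cp T$ is the sum of the capacities of the resulting pieces, minus $\sum_{i<k}\chi_{I_i}$. Let $y$ run over the states of those pieces. By \eqref{m1},
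\[
\sum_y|y|\big(g(y)-g(x)\big)\lesssim b_n\sum_y(|y|/n)^{1/4}\lesssim b_nk^{3/4}
\]
for large $n$. By Proposition \ref{average},
\[
\E\Big[\sum_{i<k}\chi_{I_i}\Bigm|E_k\Big]\ge c_n^2\sum_{i\ne j}\E\Big[\sum_{u\in A_i,v\in A_j}G(u,v)\Bigm|E_k\Big]-o(b_n).
\]
Given $E_k$, Lemma \ref{count}(2) shows that a uniform vertex of $A_i$ has mean depth $\lesssim k\sqrt{n/k^3}+\sqrt{n/k}$ in $T$. So uniform vertices of $A_i$ and $A_j$ have positions within $C(n/k)^{1/4}$ of each other with probability at least $\frac12$. By \eqref{GKlim}, each pair $i\ne j$ contributes at least $c(n/k)^\beta$. The mean interaction is thus at least $ck^{2-\beta}b_n\ge ckb_n$, which dominates $Ck^{3/4}b_n$.
\end{proof}

\begin{lemma}\label{lower}
For large $n$, $\Var_x(\cp T)$ is at least $cn$ if $d\ge9$, and at least $cn\log n$ if $d=8$.
\end{lemma}
\begin{proof}
Let $A$ be a large constant. Let $M$ be large depending on $A$, and let $n>2M$. Let $\mathcal B$ be the set of unpointed $M$-blocks of size at least $M/2$. For each $Q\in\mathcal B$ we choose an event $E_Q$ about $Q$ such that, given $\cF_M$,
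\[
\Pp(E_Q)\ge q>0,\qquad\E[\bcp\,Q\mid E_Q]\le-AM^\beta.
\]
For $d=8$ we use Lemma \ref{star}, and $q$ does not depend on $M$. For $d\ge9$, $E_Q$ is the event that all displacements in $Q$ equal one fixed point of the support of $\theta$. This event is independent of the shape of $Q$, and on it $\cp Q$ is at most the height of $Q$ plus one. The required bound then follows from Lemma \ref{count}(2) and $\cc>0$.

Put $\psi_Q=\one_{E_Q}/\Pp(E_Q\mid\cF_M)-1$ and $\Psi_M=\sum_{Q\in\mathcal B}\psi_Q$. Then $\E[\Psi_M\mid\cF_M]=0$ and $\E\Psi_M^2\le2n/(qM)$. As $Q$ is unpointed, $\cp(T\setminus Q)$ is independent of $Q$ given $\cF_M$. By Lemma \ref{decomp},
\[
0\le\cp Q+\cp(T\setminus Q)-\cp T\le\sum_{u\in Q,v\notin Q}\big(G(u,v)+G(v,u)\big).
\]
The right sides add up to at most $2\sum_{\#I>M}J_I$, where $J_I$ is $J$ computed in the node $I$. This sum has mean $\lesssim nM^{\beta-1}$, by Proposition \ref{energy} and Lemma \ref{nodes}(1). Using $\psi_Q\ge-1$ and Lemma \ref{nodes}(4), we obtain
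\[
\E[\Psi_M\cp T]\le-(cA-C)nM^{\beta-1}.
\]
Fix $A$ with $cA-C\ge1$. Then $\E[\Psi_M\cp T]^2/\E\Psi_M^2\ge\frac q2nM^{2\beta-1}$. For $d\ge9$, one value of $M$ and the Cauchy--Schwarz inequality finish the proof. For $d=8$, $\Psi_M$ is $\cF_{M/16}$-measurable, so the variables $\Psi_{16^l}$ are orthogonal. Bessel's inequality gives the result.
\end{proof}

\subsection{Proof of Theorem \ref{clt} (3) and (4)}
Let $d=6$ or $7$. Fix $n$ and $K=\varepsilon\sqrt n$, and consider the functionals
\[
H_K(T)=\sum_{u,v\in T}G_K(X_v-X_u),\qquad\Phi=\cp+c_n^2H_K.
\]
The interaction of $\Phi$ is $\chi-c_n^2J[G_K]$. Its $L^2(\Pp_y)$ norm is $\lesssim b_{|y|}$ for all $|y|\le n$. For $\delta n\le|y|\le n$, with $\delta$ fixed, Propositions \ref{energy} and \ref{average} improve this to $(C\varepsilon^{\beta/3}+o(1))b_n$. So the function $\tau_\Phi$ of Proposition \ref{moment}, with $p=2$, satisfies
\[
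\tau_\Phi(m)\lesssim b_m\quad(m\le n),\qquad\limsup_n\tau_\Phi(n)/b_n\lesssim\delta^{-1/4}\varepsilon^{\beta/3}+\delta^{1/4}.
\]
The function $\tau_\Phi$ is nondecreasing, and $2^{j/2}b_{2^{-j}n}/b_n\lesssim(1+j)^22^{-j/4}$ when $2^{-j}n\ge2$. Hence \eqref{m2} and dominated convergence give
\begin{equation}\label{key}
\lim_{\varepsilon\to0}\limsup_n\big\|b_n^{-1}\bcp\,T+n^{-\beta}\bar H_{\varepsilon\sqrt n}(T)\big\|_2=0.
\end{equation}

Under $\Pp_{(n,\circ)}$, the measure $n^{-1}\sum_u\delta_{n^{-1/4}X_u}$ converges in law to the occupation measure of $W$ \cite{Al93b}. Finite variances suffice for this: it follows from the convergence of the subtree spanned by finitely many uniform vertices \cite{Al93a} and the central limit theorem along its branches. By \eqref{GKlim}, the variables $n^{-\beta}H_{\varepsilon\sqrt n}$ converge in law to $\mathcal I_\varepsilon$, jointly for finitely many $\varepsilon$. For fixed $\varepsilon$ they are uniformly bounded.

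It now follows from \eqref{key} that $\mathcal I_\varepsilon-\E\mathcal I_\varepsilon$ is Cauchy in $L^2$. It also follows that $\mathcal C_n/b_n\to-\gamma_d$ in law, with convergence of the variances.

Finally, Lemma \ref{star} and uniform integrability give $\E(\gamma_d-ck/2)_+\ge\frac12ck\cdot k^{-Ck}$ for all large $k$. For a Gaussian or constant variable, the left side would be $O(e^{-c'k^2})$. So $\gamma_d$ is neither.\qed

\subsection{The variance in dimensions \texorpdfstring{$d\ge8$}{d>=8}}
Put $s(x)=\Var_x(\cp T)/|x|$. Squaring $\bcp\,T=t+\sum_i\bcp\,P_i$ gives
\begin{equation}\label{srec}
s(x)-\cP s(x)=\frac{r(x)}n,\qquad r(x)=\E_xt^2+2\E_x\Big[t\sum_i\bcp\,P_i\Big].
\end{equation}

\begin{proposition}\label{variance}
There are constants $\sigma_d>0$ such that $s(x)\to\sigma_d^2$ if $d\ge9$, and $s(x)\sim\sigma_8^2\log n$ if $d=8$.
\end{proposition}
\begin{proof}
Positivity will follow from Lemma \ref{lower} once the limits exist. For $d\ge9$, \eqref{m1} and \eqref{crude} give $|r(x)|\lesssim n^{9/10}$, and Lemma \ref{rec} applies.

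Let $d=8$. Let $\Theta_j$ be the sum of $t_I$ over the nodes $I\ne T$ that are not singletons and have size in $(2^{-j-1}n,2^{-j}n]$. Then $\sum_i\bcp\,P_i=\sum_{0\le j\le\log_2n}\Theta_j$. By \eqref{m1} and Lemma \ref{nodes}(2), $\|t\|_p$ and $\|\Theta_j\|_p$ are $O(\sqrt n)$ for $p=\frac{41}{20}$.

\emph{Step 1: distant scales decorrelate.} We claim that
\begin{equation}\label{decor}
|\E[t\Theta_j]|\lesssim n\big(2^{-j/600}+(\log n)^{-2}\big),\qquad1\le j\le\log_2n.
\end{equation}
Take $M=2^{-j/2}n$ and $K=2^{-j/100}\sqrt n$. Define $\tilde t$ by the last expression in \eqref{toll}, with $\cc^2J_M[G_K]$ in place of $\chi$. By Propositions \ref{energy} and \ref{average} and by \eqref{block},
\[
\|t-\tilde t\|_2\lesssim\sqrt n\big(2^{-j/600}+(\log n)^{-2}\big).
\]
The variable $\tilde t$ depends only on $\cF_M$, on the displacements along the edges between $M$-blocks, and on the displacements along the root-to-mark paths of the pointed blocks.

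Call a node $I$ inside a block $Q$ \emph{spinal} if all the nodes from $Q$ down to $I$, both included, are pointed. A non-spinal node contains no edge of those paths. Given $\cF_M$ and the split data of the nodes above it, its increment is therefore centred and independent of $\tilde t$. So only spinal nodes contribute to $\E[\tilde t\Theta_j]$.

We bound the probability $q$ that a uniform vertex lies in a spinal node of size at most $2^{-j}n$. By Lemma \ref{nodes}(3), its block is smaller than $2^{-3j/4}n$ with probability $O(2^{-j/4})$. By Lemma \ref{split}(3), as a pointed state $y$ grows,
\[
\sum_{y'\text{ pointed}}\cP(y,y')(|y|/|y'|)^{1/4}\longrightarrow\tfrac45<1.
\]
Hence $|y|^{-1/4}$ is a supermartingale along the tagged chain, provided the chain is killed at unpointed states and stopped below a fixed size. Optional stopping gives $q\lesssim2^{-j/16}$. By Lemma \ref{nodes}(2), the spinal part of $\Theta_j$ has $L^2$ norm $\lesssim2^{-j/32}\sqrt n$. This proves \eqref{decor}.

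\emph{Step 2: the top scales converge.} Fix the type of $x$, an integer $j$, and $\delta<2^{-j-1}$. The number of nodes larger than $\delta n$ is tight. Consider the ternary tree formed by these nodes and their major pieces, labelled by types and by sizes divided by $n$. By Lemma \ref{split}(1), it converges in law to the iterated Dirichlet splitting stopped at mass $\delta$, whose masses have no atoms after the first split. The minor pieces have a tight total size. Being unpointed, they do not affect the positions of the other blocks.

Given these data, the root-to-mark displacements of the pointed $\delta n$-blocks are independent. After division by $n^{1/4}$ they converge in law, by Lemma \ref{count}(4) and the central limit theorem. Now compute $n^{-1/2}J_{\delta n}[G_{\varepsilon\sqrt n}]$ in each node $I$ larger than $2^{-j-1}n$. By \eqref{GKlim}, these variables converge in law jointly with the sizes. Multiplied by $\cc^2$, they approximate the $n^{-1/2}\chi_I$ in probability, uniformly in large $n$, as $\delta\to0$ and then $\varepsilon\to0$. This again follows from Propositions \ref{energy} and \ref{average} and \eqref{block}. Therefore the $n^{-1/2}\chi_I$ converge in law jointly with the sizes.

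In particular, $\E_x\chi/\sqrt n$ converges for each type. Let $f(x)=B_\circ|x|^{-1/2}$ on unpointed states and $f(x)=B_\bullet|x|^{-1/2}$ on pointed ones. By Lemma \ref{split}(3), $\sqrt n(f-\cP f)$ tends to $-B_\bullet/2$ and to $-B_\circ/2$ on the two types respectively. In view of \eqref{grec}, we can choose $B_\circ,B_\bullet$ so that $(g-f)-\cP(g-f)=o(n^{-1/2})$. Lemma \ref{rec} then gives
\[
g(x)=\cc+f(x)+o(n^{-1/2}).
\]
Inserting this in \eqref{toll}, the $n^{-1/2}t_I$ converge jointly in law as well. By the $L^p$ bounds, $\E t^2/n$ and $\E[t\Theta_j]/n$ converge. By \eqref{decor}, $r(x)/n$ converges for each type.

\emph{Step 3: solving the recursion.} Now let $f(x)=A\log|x|\pm B$, with the sign given by the type. By Lemma \ref{split}(3), $f-\cP f\to\frac23(A\pm B)$. By \eqref{srec} and Step 2, we can choose $A,B$ so that $(s-f)-\cP(s-f)\to0$. Lemma \ref{rec} gives $s(x)=(A+o(1))\log n$.
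\end{proof}

\subsection{Proof of Theorem \ref{clt} (1), (2) and Theorem \ref{range}}
\begin{proof}[Proof of Theorem \ref{clt} (1) and (2)]
Let $a_n^2=n$ if $d\ge9$, and $a_n^2=n\log n$ if $d=8$. Use the $M$-blocks with $M=n(\log n)^{-100}$. By \eqref{m2}, the $L^2$ norm of $\bcp\,T-\sum_Q\bcp\,Q$ is $O(\sqrt nM^{-1/10})$ if $d\ge9$, and $O(\sqrt n\log\log n)$ if $d=8$. In both cases it is $o(a_n)$.

Given $\cF_M$, the variables $\bcp\,Q$ are independent and centred. By Lemma \ref{nodes}(3), the blocks smaller than $M/\log n$ have mean total size $o(n)$. So by Proposition \ref{variance}, the conditional variance of $a_n^{-1}\sum_Q\bcp\,Q$ tends to $\sigma_d^2$ in probability. By \eqref{crude}, with $p=\frac{41}{20}$,
\[
\sum_Q\E\big[|\bcp\,Q|^p\bigm|\cF_M\big]\lesssim nM^{p/2-1}(\log n)^p=o(n^{p/2}).
\]
Lyapunov's theorem, applied conditionally on $\cF_M$, gives the Gaussian limit. The convergence of the variances is Proposition \ref{variance}.
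\end{proof}

\begin{proof}[Proof of Theorem \ref{range}]
Let $\Phi$ be the number of occupied sites. For a partition $(A_i)$ of $A$, the difference $\sum_i\Phi(A_i)-\Phi(A)$ is nonnegative. It is at most the number of pairs of vertices in different parts that share a position. So we may argue with $G$ replaced by $\one_{\{0\}}$.

We repeat the proof of Proposition \ref{energy} with $\beta=\frac25$ and $\lambda=\frac4{15}$. Only the terms $j=j'=0$ remain. Since $d\ge\frac{32}5$, the power of the $r_i$ to be summed is at most
\[
r_{\max}^{6/5}(r_{\max}r_{\rm mid})^{-16/5}\le(s_0s_1s_2)^{\lambda-2}.
\]
The second moment for two pieces is thus $\lesssim(mm')^{\beta/2+3\lambda/4}=(mm')^{2/5}$, and so $\|J[\one_{\{0\}}]\|_2\lesssim n^{2/5}$. As $\chi\le n$, interpolation gives $\|\chi\|_p\lesssim n^{5/12}$ for $p=\frac{41}{20}$. Also $\liminf g>0$, by Theorem \ref{lln} and $\#R_n\ge\cp R_n$.

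The arguments given above for $d\ge9$, in Lemma \ref{lower}, Proposition \ref{variance} and the preceding proof, use only these properties and the fact that $\beta\in[\frac14,\frac12)$. They apply with $\beta=\frac5{12}$.
\end{proof}

\section{Open problems}\label{s5}
\subsection{Moments of the offspring law}
The fifth moment in Theorem \ref{clt} is used for Lemma \ref{split}(2); elsewhere three moments suffice. We do not know the optimal condition. We expect that a finite variance is not enough, because a single vertex of large degree can remove a large amount of capacity.

\subsection{The infinite model and the size of the range}
The conjecture in \cite[Section 5.2]{BW} has a second half, about the first $n$ vertices of the infinite model, which we have not addressed. The heuristic in \cite[Section 1]{BH3} suggests that the limit there may not be Gaussian. For $\#R_n$, we expect the regimes (2), (3) and (4) of Theorem \ref{clt} to appear in dimensions $6$, $5$ and $4$. Our proof does not cover these cases, since it uses the smoothness of $G_K$.

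\begin{thebibliography}{99}
\bibitem{Al91} D. Aldous. Asymptotic fringe distributions for general families of random trees. \emph{Ann. Appl. Probab.} 1 (1991).
\bibitem{Al93a} D. Aldous. The continuum random tree III. \emph{Ann. Probab.} 21 (1993).
\bibitem{Al93b} D. Aldous. Tree-based models for random distribution of mass. \emph{J. Stat. Phys.} 73 (1993).
\bibitem{Al94} D. Aldous. Recursive self-similarity for random trees, random triangulations and Brownian excursion. \emph{Ann. Probab.} 22 (1994).
\bibitem{ASS1} A. Asselah, B. Schapira and P. Sousi. Capacity of the range of random walk on $\Z^d$. \emph{Trans. Amer. Math. Soc.} 370 (2018).
\bibitem{ASS2} A. Asselah, B. Schapira and P. Sousi. Capacity of the range of random walk on $\Z^4$. \emph{Ann. Probab.} 47 (2019).
\bibitem{BH1} T. Bai and Y. Hu. Capacity of the range of branching random walks in low dimensions. arXiv:2104.11898.
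\bibitem{BH2} T. Bai and Y. Hu. Convergence in law for the capacity of the range of a critical branching random walk. arXiv:2203.03188.
\bibitem{BH3} T. Bai and Y. Hu. A central limit theorem for the range of random walk indexed by an infinite tree. arXiv:2511.17101.
\bibitem{BW} T. Bai and Y. Wan. Capacity of the range of tree-indexed random walk. arXiv:2004.06018.
\bibitem{JO} N. Jain and S. Orey. On the range of random walk. \emph{Israel J. Math.} 6 (1968).
\bibitem{Ja06} S. Janson. Random cutting and records in deterministic and random trees. \emph{Random Structures Algorithms} 29 (2006).
\bibitem{Ja16} S. Janson. Asymptotic normality of fringe subtrees and additive functionals in conditioned Galton--Watson trees. \emph{Random Structures Algorithms} 48 (2016).
\bibitem{La} G. Lawler. \emph{Intersections of Random Walks}. Birkh\"auser, 1991.
\bibitem{LG} J.-F. Le Gall. Propri\'et\'es d'intersection des marches al\'eatoires I. \emph{Comm. Math. Phys.} 104 (1986).
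\bibitem{LL1} J.-F. Le Gall and S. Lin. The range of tree-indexed random walk. arXiv:1307.5221.
\bibitem{LL2} J.-F. Le Gall and S. Lin. The range of tree-indexed random walk in low dimensions. arXiv:1401.7830.
\bibitem{Ro} U. R\"osler. A limit theorem for ``Quicksort''. \emph{RAIRO Inform. Th\'eor. Appl.} 25 (1991).
\bibitem{Sc} B. Schapira. Capacity of the range in dimension 5. \emph{Ann. Probab.} 48 (2020).
\bibitem{Sp} F. Spitzer. \emph{Principles of Random Walk}, 2nd ed. Springer, 1976.
\bibitem{Zhu} Q. Zhu. On the critical branching random walk III: the critical dimension. arXiv:1701.08917.
\end{thebibliography}
\end{document}
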